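\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{para}[thm]{}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\FQ}{\mathbf F_Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ran}{r_{\mathrm{an}}}
\newcommand{\pD}{{}^p\!D}
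\DeclareMathOperator{\tr}{tr}

\title{Twisted factorization statistics and low-lying zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katz and Sarnak predicted that the low zeros of the $L$-functions of elliptic curves over $\Fq(t)$, ordered by height, behave like the eigenvalues of a large orthogonal matrix. This is known if $q$ tends to infinity first. We keep $q$ fixed and large, and prove the predicted one-level density, among equations with smooth total space, for Fourier support of length proportional to $\log q$. The theorem applies equally to odd hyperelliptic curves of any genus, and to all curves $x^\alpha+y^\beta+\cdots=0$. It follows that the Jacobians in each family have average analytic rank $\frac12+O(1/\log q)$, and that all but a proportion $O(1/\log q)$ have rank at most one. The proof is a vanishing theorem for the cohomology of a space of smooth surfaces.
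\end{abstract}
\maketitle

\section{Introduction}

\subsection{A question and an answer: low zeros over a fixed finite field}

\begin{para}
Fix coprime integers $\alpha,\beta\geq2$. Put $w=\alpha\beta$ and $g=(\alpha-1)(\beta-1)/2$. Let $\Pol$ be the affine space of polynomials
\[ f=x^\alpha+y^\beta+\sum c_{ij}x^iy^j, \]
the sum being over those $i,j\geq 0$ for which $w_{ij}=w-\beta i-\alpha j$ is positive. If the curve $f=0$ is smooth, it has genus $g$. The pair $(2,3)$ gives all elliptic curves, and $(2,2g+1)$ gives all hyperelliptic curves with a marked Weierstrass point. The pairs $(3,4)$ and $(3,5)$ give the families attached to the Weyl groups $E_6$ and $E_8$.
\end{para}

\begin{para}
Throughout, $\Fq$ has characteristic $p>2g+1$. Let $X=X_d$ be the vector space of equations of height at most $d$, meaning that each $c_{ij}$ is a polynomial in $t$ of degree at most $dw_{ij}$. Put $N=\dim X$. A point $c\in X$ defines a projective surface $\mathcal S_c\to\PP^1$. If $c\in X(\Fq)$ and the generic fiber is smooth, let $J_c$ be its Jacobian and $\ran(c)$ the order of vanishing of $L(J_c,s)$ at $s=1$. Let $U=U_d\subset X$ be the open set where $\mathcal S_c$ is smooth. For large $d$ it contains a proportion $1-O(1/q)$ of the $\Fq$-points.
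\end{para}

\begin{para}
For $c\in U(\Fq)$, the normalized Frobenius on the interesting part of $H^2(\mathcal S_c)$ is a conjugacy class $\Theta_c$ in $O(n)$, where $n=2g(wd-2)$, and $L(J_c,s)=\det(1-q^{1-s}\Theta_c)$. Let $\phi$ be a function on $\mathbf R$ whose Fourier transform is real, even, continuous and compactly supported. The \emph{one-level density} is
\[ Z_\phi(c)=\frac1n\sum_{k\in\mathbf Z}\widehat\phi(k/n)\tr\Theta_c^k. \]
For Schwartz functions this is, by Poisson summation, the sum of $\phi$ over the zeros of the $L$-function, rescaled to have mean spacing one. The density conjecture of Katz and Sarnak \cite{KS} predicts that its average tends to $\widehat\phi(0)+\frac12\phi(0)$ as $d\to\infty$.
\end{para}

\begin{para}
If one lets $q\to\infty$ before $d$, statements of this kind follow from Deligne's equidistribution theorem and a monodromy computation \cite{Ka05}. But the analogy with the integers calls for the other order of limits:
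\begin{quote}\emph{What happens if the field stays fixed and only the height grows?}\end{quote}
The difficulty is that $\tr\Theta_c^k$ is a sum over about $q^k$ primes. Once $k$ is a large multiple of $d$ there are far more primes than curves, and nothing can be gained by averaging one prime at a time.
\end{para}

\begin{thm}\label{density}
There are constants $q_0$ and $\kappa>0$, depending only on $(\alpha,\beta)$, with the following property. If $q\geq q_0$ and $\widehat\phi$ is supported in $[-\kappa\log q,\kappa\log q]$, then
\[ \lim_{d\to\infty}\frac1{|U_d(\Fq)|}\sum_{c\in U_d(\Fq)}Z_\phi(c)=\widehat\phi(0)+\tfrac12\phi(0). \]
\end{thm}

\begin{thm}\label{ranks}
Fix $q\geq q_0$. Among all $c\in X_d(\Fq)$ with smooth generic fiber, consider the proportion with $\ran=0$, the proportion with $\ran=1$, and the average of $\ran$. As $d\to\infty$, every limit point of each of these three quantities is $\frac12+O(1/\log q)$.
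\end{thm}

\begin{rem}
The Mordell--Weil rank is at most $\ran$, and equality implies the full Birch--Swinnerton-Dyer conjecture \cite{Ta,KT}. So in every genus the average rank is at most $\frac12+O(1/\log q)$, and all but a proportion $O(1/\log q)$ of the Jacobians have rank at most one. A proportion at least $\frac12-O(1/\log q)$ have rank zero and satisfy the conjecture. We do not construct points when $\ran=1$. Nor do we reach unbounded support for a single $q$, which is what would be needed to remove the error terms.
\end{rem}

\begin{para}
Both theorems rest on an estimate for a factorization statistic. Hyde \cite{Hy} expressed the average of any such statistic in terms of the cohomology of a configuration space, and Petersen and Tosteson \cite{PT} derived his formula from the trace formula. Our statistic is the indicator function of primes, twisted by the coefficients of an $L$-function. For a place $P$ of $\Fq(t)$ let $\lambda_c(P)$ be the normalized trace of Frobenius on $H^1$ of the fiber of $\mathcal S_c$ over $P$, and put
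\[ \Pi_k(c)=q^{-k/2}\sum_{\deg P=k}k\,\lambda_c(P),\qquad \delta=\frac1{1000gw}. \]
The Riemann hypothesis bounds $\Pi_k(c)$ by $O(d)$. On average one can save a power of the size of the family.
\end{para}

\begin{thm}\label{primes}
There is a constant $C$, depending only on $(\alpha,\beta)$, such that for all integers $k\geq2$ and $1\leq r\leq\min(k,\delta d)$,
\[ \Big|q^{-N}\sum_{c\in U(\Fq)}\Pi_k(c)\Big|\leq C^{d+k}q^{-r/2}. \]
\end{thm}

\begin{para}
Here is the idea. A prime of large degree has many simple roots. We mark some of them and hold them fixed, which costs a factor $q^{1/2}$ per root. A Lefschetz theorem then lets us test the cohomology of $U$ near surfaces that are very singular above every marked root. The singularities can be smoothed independently, and each contributes a saving of $q^{-1}$. The net gain is $q^{-1/2}$ per root.
\end{para}

\begin{para}
The earlier density theorems that we know for these families, over a fixed global field, have support inside $(-1,1)$. For elliptic curves see Brumer \cite{Br}, and Young \cite{Yo}, who reaches $7/9$ over $\mathbf Q$ under GRH. For hyperelliptic curves over number fields see the conditional results of Jeong--Park \cite{JP}. Selmer groups give bounds on the average Mordell--Weil rank \cite{dJ,BG}. Bhargava--Shankar--Wang \cite{BSW} obtain $1.05$ for elliptic curves and $3/2$ for odd hyperelliptic curves, over global fields of characteristic other than $2,3,5$. Landesman \cite{La} computes average Selmer groups with $q\to\infty$ first.

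More is known for quadratic twists. Goldfeld's conjecture over $\mathbf Q$ has been announced in \cite{OAI}. Over a fixed large $\Fq$, homological stability gives Selmer statistics \cite{EL}, as well as moments and low zeros of quadratic Dirichlet $L$-functions \cite{BDPW,MPPRW,Wa}. These stability theorems use that the parameter space is a configuration space, which $U$ is not.
\end{para}

\subsection{Plan of the paper}

\begin{para}
Section \ref{route} deduces the three theorems from one cohomological statement, Theorem \ref{vanishing}. Section \ref{geometry} proves that statement, and is purely geometric.
\end{para}

\begin{para}
Several ingredients are borrowed. Deducing global vanishing from local monodromy without invariants is familiar from hyperplane arrangements \cite{CDO}, and from the work of Sawin and Shusterman \cite{SS}. Sawin \cite{Sa} combines vanishing with Katz's bounds on Betti numbers to estimate factorization statistics, and low-degree descriptions of discriminant complements are used for a similar purpose in \cite{GWX}. The resolution in Lemma \ref{resolution} is a multilinear form of the resolution of a power of the maximal ideal \cite{BE}. Lemma \ref{sieve} follows Poonen \cite{Po}, Lemma \ref{tougeron} follows Tougeron \cite{To}, and the computation of monodromy by moments follows Katz \cite{Ka05}.
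\end{para}

\section{The route to the density theorem}\label{route}

\subsection{The cast of characters}

\begin{para}
Sheaves have $\overline{\mathbf Q}_\ell$-coefficients, $\one$ is the constant sheaf, and cohomology is geometric. We fix an embedding $\overline{\mathbf Q}_\ell\to\mathbf C$ and use Deligne's theory of weights \cite{De,BBD}. Implied constants and the letter $C$ depend only on $(\alpha,\beta)$ unless we say otherwise, and $o(1)$ refers to $d\to\infty$ with $q$ fixed. The hypothesis $p>2g+1$ implies $p\nmid 2w(2g-1)$.
\end{para}

\begin{para}
Put $f_0=x^\alpha+y^\beta$, the origin of $\Pol$. Give $x,y,c_{ij}$ the weights $\beta,\alpha,w_{ij}$. This defines an action of $\Gm$ on $\Pol$ and on the family of curves. The algebra $\mathcal R=\OO_{\Pol}[x,y]/(f_x,f_y)$ is free of rank $2g$, with basis $x^iy^j$ for $i\leq\alpha-2$ and $j\leq\beta-2$. Let $\Delta$ be the determinant of multiplication by $f$ on $\mathcal R$. It vanishes exactly on the singular curves, it lies in the ideal $(f,f_x,f_y)$, and $\Delta(f_0+b)=b^{2g}$ for a constant $b$.
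\end{para}

\begin{para}\label{sheafF}
The closure of $f=0$ in $\PP(\beta,\alpha,1)$ has one point at infinity and is smooth there. Hence it is integral. Let $\F$ be the sheaf on $\Pol$ of first cohomology groups of these curves, twisted so as to be pure of weight $0$ and symplectic on $\{\Delta\neq0\}$. The total space of the family is smooth, and the other two cohomology sheaves are constant. By the decomposition theorem, $\F$ is therefore the intermediate extension of its restriction to $\{\Delta\neq0\}$, and also its underived pushforward. The stalk at $f_0$ is zero. On the punctured line $f_0+b$, the sheaf is a sum of nontrivial Kummer sheaves of order dividing $w$.

The trace of Frobenius at $f\in\Pol(\FQ)$ is $\lambda(f)=Q^{-1/2}(Q-\#\{f=0\})$, and $|\lambda|\leq 2g$. The values of a random $f$ at two distinct points of $\FQ^2$ are independent and uniform. So $\lambda$ has mean $0$ and mean square $1-1/Q$. In particular $\F$ is geometrically irreducible on $\{\Delta\ne0\}$.
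\end{para}

\begin{para}\label{sheafV}
Regard the $c_{ij}$ as sections of $\OO(dw_{ij})$ on $\PP^1$. Then $\F$ induces a sheaf on $X\times\PP^1$, again called $\F$. We write $\F_c$ for its restriction to $\{c\}\times\PP^1$ and $\F_\tau$ for its restriction to $X\times\{\tau\}$. We shall often use \emph{interpolation}: the restriction of $c$ to a divisor of degree at most $d+1$ can be prescribed freely.

If $c\in U$, then $\F_c$ is a middle extension, again by the decomposition theorem. Up to twist, $H^0(\PP^1,\F_c)$ and $H^2(\PP^1,\F_c)$ are $H^1(\mathcal S_c)$ and $H^3(\mathcal S_c)$, and $H^1(\PP^1,\F_c)$ is the orthogonal complement in $H^2(\mathcal S_c)$ of a fiber and the section at infinity. So these groups form lisse sheaves on $U$. Taking $c=f_0+B$ with $B$ a squarefree binary form, we see that the first two vanish. The third is an orthogonal local system $V$ of weight $1$ and rank $n$, and $\Theta_c=q^{-1/2}\Frob|V_c$. By the trace formula,
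\begin{equation}\label{explicit}
\tr\Theta_c^k=-q^{-k/2}\sum_{b\deg P=k}\deg P\cdot\tr(\Frob_P^b\,|\,\F_c).
\end{equation}
The terms with $b=1$ sum to $-\Pi_k(c)$. Those with $b=2$ contribute $O(1)$, and the rest contribute $O(q^{-k/6})$.
\end{para}

\subsection{The case of small primes}

\begin{para}
Give $X(\Fq)$ the uniform probability measure. By interpolation, the random variables $\lambda_c(P)$ with $\deg P\leq d/2$ are pairwise independent. Hence for real numbers $u_k$,
\begin{equation}\label{bessel}
\E\Big(\sum_{k\leq d/2}u_k\Pi_k\Big)^2\leq2\sum_{k\leq d/2} ku_k^2.
\end{equation}
\end{para}

\begin{lem}\label{sieve}
For $K\geq0$, let $U^{\leq K}$ be the set of $c\in X(\Fq)$ such that $\mathcal S_c$ is smooth above all places of degree at most $K$. Then $U^{\leq K}\setminus U$ has probability $O(q^{-K-1})+o(1)$.
\end{lem}

\begin{proof}
A singularity at a given point of a fiber imposes four independent conditions on the $1$-jet of $c$. So the bad $1$-jets have codimension at least two. For $\deg P\leq d/2$, a singularity above $P$ thus has probability $O(q^{-2\deg P})$, and we sum over $\deg P>K$.

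For larger places, consider the determinant of multiplication by $f_t$ on $\mathcal R$. It is a polynomial in $t$ of degree $O(d)$. As a function of the $1$-jet at a place of degree $\lfloor d/2\rfloor$ it is monic in $c_{00}'$, so it is nonzero with probability $1-o(1)$. In that case $f_x=f_y=f_t=0$ has $O(d)$ solutions. Now add $h^p$ to $c_{00}$, with $h$ random of degree at most $d/p$. The solutions do not change. Each solution above a place of degree greater than $d/2$ lies on the new surface for at most one $h$. So the large places contribute $O(dq^{-d/p})+o(1)$.
\end{proof}

\begin{para}
Call $c$ \emph{good} if $\Delta(c)\neq0$ and $\F_c$ is geometrically irreducible at the generic point. Whenever $\Delta(c)\neq0$, the sheaf $\F_c$ has $O(d)$ singular points, and it is tame because $p>2g+1$. So $\F_c$ and its tensor square have Betti numbers $O(d)$ on the lisse locus. If $c$ is good, the symplectic form is the only invariant of the tensor square. The Riemann hypothesis for $\Sym^2\F_c$ and $\wedge^2\F_c$ then evaluates the terms with $b=2$ in \eqref{explicit}. For good $c\in U(\Fq)$ we get
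\begin{equation}\label{squares}
\tr\Theta_c^k=-\Pi_k(c)+\eta_k+O(\min(1,dq^{-k/6})),
\end{equation}
where $\eta_k=1$ for even $k$ and $\eta_k=0$ for odd $k$.
\end{para}

\begin{lem}\label{good}
The probability that $c$ is not good is $o(d^{-2})$.
\end{lem}

\begin{proof}
Reducing modulo a place of degree $d$ shows that $\Delta(c)=0$ has probability $O(q^{-d})$. Suppose $\Delta(c)\neq0$, and put $T_k=q^{-k}\sum_{\deg P=k}k\lambda_c(P)^2$. By Deligne's theorem, $T_k=\sum_i\gamma_i^k+O(dq^{-k/2})$. Here the $\gamma_i$ have modulus one, and their number is the dimension of the algebra of geometric endomorphisms of the generic fiber of $\F_c$. This number is at most $4g^2$, and by semisimplicity it is at least $2$ if $c$ is not good.

Put $k_0=\lceil4\log_qd\rceil$. By Dirichlet's approximation theorem, for some $k=jk_0$ with $j=O(1)$ all the $\gamma_i^k$ are within $1/10$ of $1$. So if $c$ is not good and $d$ is large, then $T_k>3/2$ for one of $O(1)$ values of $k$. But $T_k$ has mean $1+o(1)$ and variance $O(kq^{-k})$. Apply Chebyshev's inequality.
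\end{proof}

\subsection{Large primes: marking the roots}

\begin{para}\label{sheafK}
To treat large $k$ we write the von Mangoldt function as a convolution. For $k_1+k_2=k$, put
\[ \mathcal B=U\times\Sym^{k_1}\PP^1\times\Sym^{k_2}\PP^1. \]
Push $\F^{\boxtimes k}$ forward from $U\times(\PP^1)^k$ to $\mathcal B$. Let $\K=\K_{k_1,k_2}$ be the summand on which $\mathrm S_{k_1}$ acts trivially and $\mathrm S_{k_2}$ acts by the sign. Its trace at $(c,D_1,D_2)$ is $(-1)^{k_2}$ times the product of the $D_1$th Dirichlet coefficient of the $L$-function of $\F_c$ and the $D_2$th coefficient of its inverse. Therefore
\[ \sum_{k_1+k_2=k}(-1)^{k_2}k_1\sum_{D_1+D_2=D}\tr(\Frob\,|\,\K_{(c,D_1,D_2)}) \]
is the $D$th coefficient of the logarithmic derivative. It vanishes unless $D$ is a multiple of a single place, and equals $k\lambda_c(P)$ if $D=P$.
\end{para}

\begin{para}
The pushforward of $\K$ to $U$ is $\wedge^{k_1}V\otimes\Sym^{k_2}V[-k]$, which can have invariants. These come from divisors with many double points, so we cut such divisors away. Call $\tau$ a \emph{markable root} of $(c,D_1,D_2)$ if it is a simple point of $D_1+D_2$ and the fiber of $\mathcal S_c$ over $\tau$ is smooth. Let $\Sigma_m$ be the space of points of $\mathcal B$ together with an ordered $m$-tuple of distinct markable roots. The map $\sigma_m\colon\Sigma_m\to\mathcal B$ is \'etale. Its image is the open set $\mathcal B_m$ of points with at least $m$ markable roots. As in \cite{PT}, the point is to work with \'etale spaces in place of the ramified cover given by all the roots.
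\end{para}

\begin{lem}\label{resolution}
For $1\leq r\leq k$, the extension by zero of the constant sheaf on $\mathcal B_r$ is a successive extension of complexes $\G_m[m-r]$, for $r\leq m\leq k$. Here $\G_m$ is a direct summand of a sum of copies of $\sigma_{m!}\one$.
\end{lem}

\begin{proof}
Chains $T_0\subsetneq\cdots\subsetneq T_j$ of sets of markable roots with $|T_0|\geq r$ are parametrized by a scheme \'etale over $\mathcal B$. Its compactly supported pushforwards form a chain complex of sheaves, with differentials given by trace maps. A stalk is the chain complex of the poset of sets of at least $r$ markable roots. This poset has a largest element over $\mathcal B_r$, and is empty elsewhere. So the complex resolves our sheaf.

Filter it by $m=|T_j|$. The $m$th graded piece is induced from a complex of representations of $\mathrm S_m$. Its homology in degree $j$ is the reduced homology in degree $j-1$ of the poset of proper subsets of $\{1,\dots,m\}$ of size at least $r$. By taking complements, this is the face poset of the $(m-r-1)$-skeleton of a simplex. So the homology is concentrated in degree $j=m-r$.
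\end{proof}

\begin{para}
Let $T\subset\PP^1$ be a set of $m$ geometric points. The groups $H^1_c(\PP^1\setminus T,\F_c)$ form a sheaf $V_T$ on $U$, and there is an exact sequence
\[ 0\to\bigoplus_{\tau\in T}\F_\tau\to V_T\to V\to0. \]
These sheaves are lisse on the open set $U_T\subset U$ where the fibers over $T$ are smooth. For a local system $H$, put $\Omega(H)=\wedge^\bullet H\otimes\Sym^\bullet H$, graded by total degree. On $U_T$ define
\[ \M_T=\bigotimes_{\tau\in T}\F_\tau\otimes\Omega(V_T^\vee), \]
and let $\M_T^k$ be its part of degree $k$, which has weights at least $-k$. The following is our main geometric result.
\end{para}

\begin{thm}\label{vanishing}
Let $R\leq2\delta d$ be a positive integer.
\begin{enumerate}[(i)]
\item $H^j(U_T,\M_T)=0$ for $j<\min(m,R)$.
\item If $m\leq R$, then $H^*(U_T,\M_T^k)$ has weights at least $2m-k$.
\item $H^j(U,\det V)=0$ for $j<R$.
\end{enumerate}
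\end{thm}

\begin{prop}\label{weights}
If $1\leq r\leq\min(k,\delta d)$, then $H^*_c(\mathcal B_r,\K)$ has weights at most $2N+k-r$.
\end{prop}

\begin{proof}
Take $R=2r$. By Lemma \ref{resolution}, an eigenvalue of Frobenius on $H^j_c(\mathcal B_r,\K)$ occurs on $H_c^{j+m-r}(\Sigma_m,\K)$ for some $m\geq r$.

Map $\Sigma_m$ to the $m$-dimensional space of ordered configurations in $\PP^1$. The fiber over $T$ is a disjoint union of spaces
\[ U_T\times\Sym^{k_1'}(\PP^1\setminus T)\times\Sym^{k_2'}(\PP^1\setminus T),\qquad k_1'+k_2'=k-m, \]
on which $\K$ is $\bigotimes\F_\tau\otimes\K_{k_1',k_2'}$. By the K\"unneth formula, its compactly supported pushforward to $U_T$ is
\[ \bigotimes\F_\tau\otimes\wedge^{k_1'}V_T\otimes\Sym^{k_2'}V_T\,[m-k]. \]
Up to the shift, this is dual to a summand of $\M_T^{k-m}$. We now apply Poincar\'e duality on $U_T$.

If $m\leq R$, then by (ii) the cohomology of each fiber has weights at most $2N+(k-m)-2m$. Hence $H^*_c(\Sigma_m,\K)$ has weights at most $2N+k-m$, which is enough.

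If $m>R$, then by (i) the cohomology of each fiber lies in degrees at most $2N-R+k-m$. Hence $j+m-r\leq2N-R+k+m$, that is, $j\leq2N+k-r$. Since $\K$ has weights at most $0$, our eigenvalue has weight at most $j$.
\end{proof}

\begin{rem}
Neither half of this argument suffices alone. The bound on weights needs few marked roots. When there are many, we are saved by the homological shift in Lemma \ref{resolution}, which is invisible to a point count.
\end{rem}

\subsection{Back to a fixed field}

\begin{para}\label{katz}
It remains to count eigenvalues. We use the following theorem of Katz \cite[Theorem 12]{Ka01}; see \cite{WZ} for sharper constants. Let $Z\subset\A^\nu$ be defined by $\mu$ equations of degree at most $e$, let $h$ be a polynomial of degree at most $e$, and let $\psi$ be an additive character. Then the sum of the compactly supported Betti numbers of $Z$ with coefficients in the Artin--Schreier sheaf $\mathcal L_{\psi(h)}$ is at most $C_e^{\nu+\mu}$, where $C_e$ depends only on $e$.
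\end{para}

\begin{lem}\label{certificate}
There is a bundle of affine spaces $\widetilde U\to U$, of constant rank, such that $\widetilde U$ is defined in an affine space of dimension $O(d)$ by $O(d)$ equations of degree $O(1)$.
\end{lem}

\begin{proof}
Let $s_0,s_1$ be homogeneous coordinates on $\PP^1$. The algebra $\mathcal R$ induces the vector bundle $\bigoplus\OO(-d(\beta i+\alpha j))$ on $\PP^1$, which is independent of $c$. Multiplication by $f$, $\partial f/\partial s_0$ and $\partial f/\partial s_1$ is a map
\[ \mathcal R(-wd)\oplus\mathcal R(1-wd)^{\oplus2}\to\mathcal R, \]
given by polynomials of bounded degree in the coefficients of $c$. By Euler's relation it is surjective if and only if $c\in U$. In that case its kernel has degree $O(d)$ and no summand of positive degree. So for a suitable $e=O(d)$, independent of $c$, the map is surjective on global sections after twisting by $\OO(e)$. Conversely, if the sections $s_0^e$ and $s_1^e$ of $\mathcal R(e)$ are both in the image, then $c\in U$. Let $\widetilde U$ parametrize $c$ together with preimages of these two sections.
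\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
For $Q=q^\nu$ let $S(\nu)$ be the sum of $\Pi_k$ over $U(\FQ)$, formed over the constant field $\FQ$. We first claim that $S(\nu)=O_{d,k,q}(Q^{N-r/2})$. Apply the trace formula to $\K$ on $\mathcal B_r$. By \S\ref{sheafK} and Proposition \ref{weights}, the claim holds if we keep only the primes of good reduction. If $\Delta(c)\neq0$, there are $O(d)$ other primes, and they contribute $O_{d,k}(Q^{N-k/2})$ in all. The locus $\Delta(c)=0$ has codimension at least $d$, and $\Pi_k=O(d)$ on it by \eqref{explicit}. This proves the claim.

Next we write $S(\nu)$ as an exponential sum of low degree. For a monic $D$ of degree $k$, let $N_c(D)$ be the number of solutions of $f=0$ in $\FQ[t]/(D)$. Then
\[ S(\nu)=\sum_{k_1+k_2=k}k_1\sum_{c\in U(\FQ)}\ \sum_{D_1,D_2}\mu(D_2)\big(1-Q^{-k}N_c(D_1D_2)\big), \]
where $D_i$ is monic of degree $k_i$ and $D=D_1D_2$ is squarefree. We encode the ingredients as follows.
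\begin{itemize}
\item Summing over $\widetilde U$ in place of $U$ multiplies the sum by a fixed power of $Q$.
\item $D$ is squarefree if and only if $h_1D+h_2D'=1$ has a solution with $\deg h_1<k-1$ and $\deg h_2<k$. The solution is then unique.
\item $N_c(D)$ counts the solutions of $f(\xi,\eta)=h_3D$ with $\deg\xi,\deg\eta<k$ and $\deg h_3\leq w(d+k)$.
\item By Pellet's formula, $(-1)^{k_2}\mu(D_2)$ is the quadratic character of the discriminant of the trace form on $\FQ[t]/(D_2)$. Hence
\[ \mu(D_2)=(-\mathfrak g_Q)^{-k_2}\sum_{\deg h_4<k_2}\psi_Q(\operatorname{Tr}h_4^2), \]
where $\psi_Q$ is the lift to $\FQ$ of a fixed nontrivial character and $\mathfrak g_Q$ is its quadratic Gauss sum. We have $-\mathfrak g_Q=(-\mathfrak g_q)^\nu$. Moreover $\operatorname{Tr}h_4^2$ is the coefficient of $t^{k_2-1}$ in $h_5$, where $h_4^2D_2'=h_5+h_6D_2$ and $\deg h_5<k_2$.
\end{itemize}
Taking the coefficients of all these polynomials as variables, we have $O(d+k)$ variables and equations, of bounded degree. By \S\ref{katz} and the trace formula, $S(\nu)=\sum_\gamma n_\gamma\gamma^\nu$, with distinct nonzero $\gamma\in\mathbf C$ and nonzero integers $n_\gamma$ such that $\sum|n_\gamma|\leq C^{d+k}$. The claim forces $|\gamma|\leq q^{N-r/2}$ for every $\gamma$. Now put $\nu=1$.
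\end{proof}

\begin{prop}\label{sign}
We have $|q^{-N}\sum_{c\in U(\Fq)}\det\Theta_c|\leq C^dq^{-\lfloor\delta d\rfloor/2}$.
\end{prop}

\begin{proof}
By Theorem \ref{vanishing}(iii) and duality, it suffices to bound the Betti numbers of $\det V$ by $C^d$. We may compute them on the smooth affine variety $\widetilde U$, and we follow the method of \cite{Ka01}. Let $Z_j$ be a general linear section of $\widetilde U$ of dimension $j$. Artin vanishing and the affine weak Lefschetz theorem give
\[ h^j(\widetilde U,\det V)\leq h^j(Z_j,\det V)\leq|\chi(Z_j,\det V)|+|\chi(Z_{j-1},\det V)|. \]
The geometric order of $\det V$ divides $2$ and so is prime to $p$. Hence it has the same Euler characteristics as the constant sheaf \cite{Il81}. These are at most $C^d$ by \S\ref{katz}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{density}]
Implied constants may here depend on $\phi$. Put $u_k=2\widehat\phi(k/n)/n$. Then $\sum_{k\geq1}u_k\eta_k\to\frac12\phi(0)$. By Lemma \ref{sieve}, $U$ has probability at least $1/2$ if $q_0$ and $d$ are large. So by \eqref{explicit}, \eqref{squares} and Lemma \ref{good}, it suffices to show that $\sum_ku_k\E(1_U\Pi_k)\to0$. Fix $K$. There are three ranges.
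\begin{itemize}
\item The terms with $k\leq K$ contribute $O_{K,q}(1/n)$.
\item Let $K<k\leq d/2$. For large $d$, the event $U^{\leq K}$ is independent of $\lambda_c(P)$ when $\deg P=k$, so $\E(1_{U^{\leq K}}\Pi_k)=0$. By Cauchy--Schwarz, \eqref{bessel} and Lemma \ref{sieve}, this range contributes $O(q^{-K/2})+o(1)$.
\item Let $d/2<k\leq\kappa n\log q$. Theorem \ref{primes} with $r=\lfloor\delta d\rfloor$ bounds $\E(1_U\Pi_k)$ by $C^{d+2gw\kappa d\log q}q^{-r/2}$. This decays exponentially in $d$ if $\kappa$ is small and $q_0$ is large.
\end{itemize}
Let $d\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ranks}]
We first work on $U$. Put $\sigma=\kappa\log q$ and $\widehat\phi(u)=\sigma^{-1}\max(0,1-|u|/\sigma)$. Then $\phi\geq0$ and $\phi(0)=1$, so $\ran\leq Z_\phi$ by Poisson summation. Thus the average of $\ran$ is at most $\frac12+\sigma^{-1}+o(1)$. Since $n$ is even, $(-1)^{\ran}=\det\Theta_c$. By Proposition \ref{sign}, a proportion $\frac12+o(1)$ have odd analytic rank, if $q_0$ is large. Hence the proportion with $\ran\geq2$ is at most $(2\sigma)^{-1}+o(1)$. All three assertions follow for $U$.

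The complement of $U$ has probability $O(1/q)+o(1)$. By Cauchy--Schwarz it now suffices to show that $\E(\ran^2)=O(1)$ for large $d$. We always have $\ran=O(d)$, so by Lemma \ref{good} we need only consider good $c$. For these, $L(J_c,s)=\det(1-q^{1-s}\Theta)$ with $\Theta$ unitary of size $O(d)$. Also $\tr\Theta^k=-\Pi_k+O(1+dq^{-k/2})$, since $\F_c$ differs from its middle extension at $O(d)$ points. With $K=\lfloor d/2\rfloor$, positivity of the Fej\'er kernel gives
\[ \ran\leq\frac1K\sum_{|k|<K}\Big(1-\frac{|k|}K\Big)\tr\Theta^k\leq O(1)+\Big|\frac2K\sum_{0<k<K}\Big(1-\frac kK\Big)\Pi_k\Big|. \]
Now apply \eqref{bessel}.
\end{proof}

\section{Cohomology of the space of smooth surfaces}\label{geometry}

\subsection{Conventions and a Lefschetz lemma}

\begin{para}\label{facts}
From now on we work over $\overline{\mathbf F}_q$, except when speaking of weights. We write $Y_{(y)}$ for a strict henselization. On such schemes one first works with finite coefficients, for which all cohomology groups that occur are finite, and then passes to the limit. We use three standard facts.

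\emph{Contraction.} If $\Gm$ acts linearly with positive weights on an affine space $Y$, and $P$ is an equivariant complex, then $R\Gamma(Y,P)=P_0$ \cite{Sp}.

\emph{K\"unneth formula.} Let $\rho=(\rho_i)\colon S\to(\prod Y_i)_{(y)}$ be the strict henselization of a smooth morphism. Let $S_i^\circ\subset(Y_i)_{(y_i)}$ be open subsets carrying constructible complexes $P_i$. Then
\[ R\Gamma\Big(\bigcap\rho_i^{-1}S_i^\circ,\ \bigotimes\rho_i^*P_i\Big)=\bigotimes R\Gamma(S_i^\circ,P_i). \]
This is smooth base change combined with the K\"unneth formula for direct images \cite[Th.\ finitude]{SGA4h}.

\emph{Vanishing cycles.} Let $\pi\colon Y\to S$ be of finite type, with $S$ noetherian and strictly henselian with closed point $s$. Let $\G$ be a constructible sheaf which is universally locally acyclic outside a closed subset finite over $S$. For $z\in Y_s$ let $\pi_z\colon Y_{(z)}\to S$ be the localization. Then $R\pi_{z*}\G$ is constructible and commutes with local base change. If $\pi$ is proper, there is an exact triangle on $S$
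\begin{equation}\label{triangle}
R\Gamma(Y_s,\G)\to R\pi_*\G\to\bigoplus_z\mathrm{Cone}(\G_z\to R\pi_{z*}\G),
\end{equation}
where the first term is constant and $z$ runs over the points of $Y_s$ at which local acyclicity fails. See \cite[Proposition 6.1]{Or} and \cite[\S1]{Il17}.
\end{para}

\begin{lem}\label{lefschetz}
Let $P\in\pD^{\geq N}(X)$, let $Y$ be a smooth connected variety, and let $\mu\colon Y\to X$ be any morphism. Suppose that the stalks of $\mu^*P$ lie in degrees $\geq r$ outside a closed subset of codimension at least $r$. Then all stalks of $\mu^*P$ lie in degrees $\geq r$.
\end{lem}

\begin{proof}
Put $e=\dim Y$. The pullback of $P$ to $Y\times X$ lies in $\pD^{\geq e+N}$. The graph of $\mu$ is cut out by $N$ equations, and restriction to the zero locus of a function lowers perverse degrees by at most one \cite[4.1.10]{BBD}. So $\mu^*P\in\pD^{\geq e}$. Let $\mathcal H$ be its lowest nonzero cohomology sheaf, in degree $j$. If $j<r$, then the support of $\mathcal H$ has dimension at most $e-r$, so $\mathcal H[-j]\in\pD^{<e}$. But then the canonical map $\mathcal H[-j]\to\mu^*P$ is zero, which is absurd.
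\end{proof}

\subsection{Smoothing singularities independently}

\begin{lem}\label{tougeron}
Let $\OO$ be a noetherian strictly henselian $\overline{\mathbf F}_q$-algebra with maximal ideal $\mathfrak m$. Suppose that $f,\tilde f\in\Pol(\OO)$ reduce to $f_0$ and are congruent modulo $\Delta(f)^2\mathfrak m$. Then the henselizations at the origin of the curves $f=0$ and $\tilde f=0$ are isomorphic over $\OO$. Moreover $f^*\F\cong\tilde f^*\F$.
\end{lem}

\begin{proof}
Write $\Delta=\Delta(f)=p_0f+p_1f_x+p_2f_y$ and $\tilde f=f+\Delta^2\epsilon$, with $\epsilon\in\mathfrak m[x,y]$. For an unknown $s$, Taylor expansion gives
\[ (1+s\Delta p_0)\,f(x+s\Delta p_1,\,y+s\Delta p_2)=f+\Delta^2(s+s^2h(s)) \]
with $h\in\OO[x,y][s]$. By Hensel's lemma we can solve $s+s^2h(s)=\epsilon$ in the henselization of $\OO[x,y]$ at the origin, with $s\equiv0$ modulo $\mathfrak m$. The resulting substitution is the identity modulo $\mathfrak m$, so it is an automorphism. This proves the first assertion.

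The special fiber of the projective family is singular only at the origin, and has $H^1=0$. Its $H^2$ maps isomorphically to that of the other fibers. So \eqref{triangle} identifies $f^*\F$ with the first direct image of the constant sheaf on the henselized curve. This proves the second assertion.
\end{proof}

\begin{para}
We now define the local models. For $a\geq1$, let $Y_a$ be the space of $\Pol$-valued polynomials in $t$ of degree less than $6ga$, with base point $y_a=f_0+t^a$. Put
\[ S_a=(Y_a)_{(y_a)},\qquad \D_a=(Y_a\times\A^1)_{(y_a,0)}, \]
and let $\pi\colon\D_a\to S_a$ be the projection. Evaluation $\D_a\to\Pol$ induces a family of curves and a sheaf $\F$ on $\D_a$. Let $\F_0$ be the restriction of $\F$ to the section $t=0$. Let $S_a^\circ\subset S_a$ be the open set over which the total space of the family is smooth. Let $S_a^{\circ\circ}\subset S_a^\circ$ be the open set where, in addition, the curve over $t=0$ is smooth.

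On $S_a^\circ$ put $\Phi_a=R^1\pi_*\F$. Define $\Phi_a^+$ in the same way, replacing $\F$ by its extension by zero from $\{t\neq0\}$.
\end{para}

\begin{prop}\label{product}
On $S_a^\circ$ we have $R\pi_*\F=\Phi_a[-1]$, the sheaf $\Phi_a$ is lisse, and $\Phi_a^+$ is an extension of $\Phi_a$ by $\F_0$.

Let $c=f_0+B\in X$, where the binary form $B$ has a simple zero, and let $T\subset\PP^1$ be finite. Let $Z$ be a set of zeros of $B$ which contains all multiple zeros and all zeros lying in $T$. Let $a_z$ be the multiplicity of $z\in Z$, and assume $6g\sum a_z\leq d$. Then there are maps $\rho_z\colon X_{(c)}\to S_{a_z}$ such that:
\begin{enumerate}[(a)]
\item Their product is the henselization of a smooth morphism.
\item The preimage of $U$ in $X_{(c)}$ is $\bigcap\rho_z^{-1}S_{a_z}^\circ$. For $z\in Z$ we have $\F_z\cong\rho_z^*\F_0$, and the locus where the curve over $z$ is smooth is the preimage of the locus where the curve over $0$ is smooth.
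\item On the preimage of $U$ there are compatible surjections with constant kernels
\[ V\to\bigoplus_{z\in Z}\rho_z^*\Phi_{a_z},\qquad V_T\to\bigoplus_{z\in Z\cap T}\rho_z^*\Phi^+_{a_z}\oplus\bigoplus_{z\in Z\setminus T}\rho_z^*\Phi_{a_z}. \]
In particular, for $z\in Z$ the extension $V_{\{z\}}$ of $V$ by $\F_z$ is pulled back from $\Phi_{a_z}^+$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with the maps. Fix $z\in Z$, put $a=a_z$ and $M=6ga$, and let $t$ be a coordinate centered at $z$. Since $p\nmid w$, we can trivialize $\OO(d)$ near $z$ so that $B\equiv t^a$ modulo $t^{2M}$. Let $c'$ be the tautological equation over $X_{(c)}$. By Weierstrass preparation, near $z$ the discriminant $\Delta(c')$ is a unit times a monic polynomial $h$ which specializes to $t^{2ga}$. Define $\rho_z$ to be the remainder of $c'$ on division by $h^3$.

At the closed point, the quotient in this division is divisible by $t^M$. So the differential of $\rho_z$ is reduction modulo $t^M$, and (a) follows by interpolation. On the henselization of $X\times\PP^1$ at $(c,z)$, Lemma \ref{tougeron} applies to $c'$ and its remainder. The surface $\mathcal S_c$ is smooth away from the fibers over $Z$. This gives (b). It also shows that the local direct image of $\F$ at $z$ is $\rho_z^*R\pi_*\F$.

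The sheaf $\F$ is locally acyclic over $X$ at the points of $\{c\}\times\PP^1$ outside $Z$, since the family of surfaces is smooth above them. Its stalks at $Z$ are zero. Because $B$ has a simple zero, \S\ref{sheafF} shows that $\F_c$ has cohomology only in degree one. So over $U$ the triangle \eqref{triangle} becomes an exact sequence
\[ 0\to\bigoplus\rho_z^*R^0\pi_*\F\to H^1(\PP^1,\F_c)\to V\to\bigoplus\rho_z^*\Phi_{a_z}\to0, \]
and the higher direct images vanish.

Every $a$ occurs in this way if $d$ is large, and $\rho_z$ has a section. Hence $\Phi_a$ is lisse and $R^0\pi_*\F$ is constant on $S_a^\circ$. A section of the latter is a section of $\F$ on a dense open subset of $\D_a$. By \S\ref{sheafF} it extends to $\D_a$, where the closed stalk is zero. So $R^0\pi_*\F=0$. This proves the first paragraph of the proposition and the first surjection. For the second, apply \eqref{triangle} to the extension by zero of $\F$ from $\PP^1\setminus T$. This sheaf is locally acyclic at $T\setminus Z$, because $\F$ is lisse there.
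\end{proof}

\subsection{Local monodromy}

\begin{prop}\label{monodromy}
Let $a\equiv-1\pmod w$ and $a\geq a_1=16w-1$. Write $\Phi=\Phi_a$. This sheaf has rank $n_a=2g(a-1)$, and the following have no nonzero sections on $S_a^{\circ\circ}$:
\begin{enumerate}[(a)]
\item the sheaf obtained from $\Phi$ and any representation of $GL(n_a)$ without $O(n_a)$-invariants;
\item $\End^0(\F_0)\otimes\Omega(\Phi^\vee)$, where $\End^0$ denotes endomorphisms of trace zero;
\item $\F_0\otimes\Omega((\Phi^+)^\vee)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{A global model.} Write $a=wd'-1$, so that $d'\geq16$. Let $Y^-\subset X_{d'}$ be the affine subspace where $\deg c_{ij}<d'w_{ij}$ for all $i,j$, and $c_{00}$ is monic of degree $a$. It is also a subspace of $Y_a$. All its surfaces are smooth above $\infty$. The action $c_{ij}(t)\mapsto u^{aw_{ij}}c_{ij}(u^{-w}t)$ of $\Gm$ contracts $Y^-$ to $y_a$.

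The sheaf $\F_{y_a}$ is the extension by zero of a sum of nontrivial Kummer sheaves on $\Gm$, so it has no cohomology. By \eqref{triangle} and base change, $\Phi$ and $\Phi^+$ agree with $V$ and $V_{\{0\}}$ on the henselization of $Y^-$ at $y_a$. This gives the rank. By contraction, it suffices to prove that the corresponding sheaves have no sections on $Y^-\cap U_{\{0\}}$.

\emph{The monodromy of $V$.} For $c\in(Y^-\cap U)(\FQ)$ we have $\tr\Theta_c=-Q^{-1/2}\sum_{\tau\in\FQ}\lambda(c(\tau))$. On all of $Y^-(\FQ)$ the summands are bounded and $16$-wise independent, with mean $0$ and variance $1-1/Q$. So the moments of the right side up to the sixteenth tend to the Gaussian moments as $Q\to\infty$. The complement of $U$ has density $O(1/Q)$, and by Cauchy--Schwarz it is negligible for the eighth moment. Hence the geometric monodromy group, which is reductive, has exactly $105$ independent invariants in $V^{\otimes8}$. A theorem of Guralnick and Tiep \cite[Theorem 1.4]{GT} says that a reductive subgroup of $O(n_a)$, $n_a\geq5$, with the same number of invariants in the eighth tensor power as $O(n_a)$ contains $SO(n_a)$. So this applies here.

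Next we find a reflection. The polynomial $f_1=f_0+xy$ has a nondegenerate critical point at the origin. At any other critical point $xy\neq0$ and $f_1=(2g-1)xy/w\neq0$. Take $c=f_1+(t-1)^2B_1$ with $B_1$ general, monic of degree $a-2$. A dimension count shows that $\mathcal S_c$ has exactly one singularity, an ordinary double point over $t=1$, and that the fiber over $0$ is smooth. By the Picard--Lefschetz formula \cite[Exp.\ XV]{SGA7}, the monodromy of the family $c+s$ around $s=0$ is a reflection on $V$. It acts trivially on $\F_0$.

The conjugates of a reflection generate $O(V)$. So the monodromy group of $\F_0\oplus V$ is $G\times O(V)$, where $G$ is the monodromy group of $\F_0$. Evaluation at $0$ is a surjective affine map $Y^-\to\Pol$, so $G$ acts irreducibly. This proves (a) and (b).

\emph{The extension.} The class of $V_{\{0\}}$ in $H^1(\F_0\otimes V^\vee)$ is the restriction to $t=0$ of a tautological class, which on each curve $\{c\}\times\PP^1$ is the identity in $H^1(\PP^1,\F_c)\otimes V_c^\vee$. Now $Y^-$ is stable under translations in $t$. If $V_{\{0\}}$ split on $Y^-\cap U_{\{0\}}$, the tautological class would therefore vanish on a dense open subset of a general curve $\{c\}\times\PP^1$. This is impossible, as $\F_c$ is a middle extension.

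So the monodromy group of $H=V_{\{0\}}^\vee$ has nontrivial unipotent radical. The radical is a subrepresentation of $\mathrm{Hom}(\F_0^\vee,V^\vee)$, which is irreducible under $G\times O(V)$. Hence it is the whole unipotent radical of the parabolic subgroup of $GL(H)$ stabilizing $V^\vee$.

By Pieri's rule, $\Omega(H)$ is a sum of Schur functors $S_\nu H$ with $\nu$ a hook. By highest weight theory, the invariants of the radical in $S_\nu H$ are
\[ S_{(\nu_1,\dots,\nu_{n_a})}V^\vee\otimes S_{(\nu_{n_a+1},\dots)}\F_0^\vee. \]
If $\nu$ has at most $n_a$ rows, then $G$ acts trivially on this space, and so has no invariants in its tensor product with $\F_0$. Otherwise the first factor is $\det V^\vee\otimes\Sym^{\nu_1-1}V^\vee$, which has no $O(V)$-invariants. This proves (c).
\end{proof}

\subsection{Gaining a second degree}

\begin{para}\label{defC}
Proposition \ref{monodromy} will give one degree of vanishing per marked root, which only pays the cost of marking it. To make a profit we need a second degree. The obstruction is the class of $\Phi^+$ in $H^1(\F_0\otimes\Phi^\vee)$, and we remove it by passing to an extension.

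Let $E$ be a super vector space of dimension $1|1$, placed in degree $1$ and weight $0$. Then $\Omega(H)$ is the free supercommutative algebra on $E\otimes H$. Suppose given an exact sequence $0\to\G\to H^+\to H\to0$ with $H$ lisse, and put $A=\Omega(H^\vee)$. The sequence corresponds to an extension of $\one$ by $\G\otimes H^\vee$. Tensor this with $E\otimes A$ and push out along the multiplication $E\otimes H^\vee\otimes A\to A$. We get an extension of graded $A$-modules
\[ 0\to\G\otimes A\to\C(H^+)\to E\otimes A\to0. \]

Suppose that $\G$ is lisse. Then $\G\otimes\Omega((H^+)^\vee)$ has an increasing filtration with graded pieces $\G\otimes\Omega^b(\G^\vee)\otimes A$, for $b\geq0$. The module $\C(H^+)$ is isomorphic to the part of the step $b\leq1$ which lies over the scalars in $\G\otimes\Omega^1(\G^\vee)=E\otimes\End(\G)$.
\end{para}

\begin{prop}\label{second}
If $a\equiv-1\pmod w$ and $a\geq a_0=64w-1$, then $H^j(S_a^\circ,\C(\Phi_a^+))=0$ for $j\leq1$.
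\end{prop}

\begin{proof}
Write $\Phi=\Phi_a$, $A=\Omega(\Phi^\vee)$ and $\D^\circ=\pi^{-1}S_a^\circ$.

\emph{Letting the marked point move.} Translation $(c,s)\mapsto c(t+s)$ induces a map $\theta\colon\D_a\to S_a$, which is the henselization of a smooth morphism. The families over $\D_a$ induced by $\theta$ and by $\pi$ differ by a translation in $t$, which takes the section $t=0$ to the section $t=s$. By base change, $\theta^{-1}S_a^\circ=\D^\circ$ and $\theta^*\Phi=\pi^*\Phi$. Moreover $\theta^*\Phi^+$ is the extension of $\pi^*\Phi$ by $\F$ given by the counit $\pi^*R\pi_*\F\to\F$. By smooth base change,
\[ R\Gamma(S_a^\circ,\C(\Phi^+))=R\Gamma(\D^\circ,\theta^*\C(\Phi^+))=R\Gamma(S_a^\circ,R\pi_*\theta^*\C(\Phi^+)). \]
We have $R\pi_*\one=\one$ and $R\pi_*\F=\Phi[-1]$. So $R\pi_*\theta^*\C(\Phi^+)$ has two cohomology sheaves, in degrees $0$ and $1$. They are the kernel and cokernel of the map
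\[ \partial\colon E\otimes A\to\Phi\otimes A \]
given by multiplication with the identity element of $\Phi\otimes\Phi^\vee$. We must show that $\operatorname{coker}\partial$ has no $H^0$, and that $\ker\partial$ has no $H^0$ or $H^1$. Note that $\partial$ comes from a map of representations of $GL(n_a)$.

\emph{The cokernel.} By the first fundamental theorem of invariant theory, the $O(n_a)$-invariants in $\Phi\otimes A$ are spanned by complete contractions. In each of these the factor $\Phi$ is paired with one of the factors $\Phi^\vee$, so the invariant lies in the image of $\partial$. Thus the cokernel has no invariants, and Proposition \ref{monodromy}(a) applies.

\emph{The kernel.} Up to signs, an element of the kernel is a pair $(\omega_1,\omega_2)$ of polynomial maps $\Phi\to\wedge^\bullet\Phi^\vee$ such that
\[ \xi\wedge\omega_1(v)+\xi(v)\omega_2(v)=0\qquad\text{for all }v\in\Phi,\ \xi\in\Phi^\vee. \]
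It is determined by $\omega_1$. Letting $\xi$ range over $v^\perp$, we see that $\omega_1$ has exterior degree at least $n_a-1$. So $\ker\partial$ is a direct summand of $\mathcal L(\Phi^\vee)$, where for $H$ of rank $e$ we put
\[ \mathcal L(H)=(\wedge^eH\oplus\wedge^{e-1}H)\otimes\Sym^\bullet H. \]
If $e\geq3$, then $\mathcal L(H)$ has no orthogonal invariants, since complete contractions in $\wedge^iH\otimes\Sym^\bullet H$ vanish for $i\geq2$. If $H$ is an extension of $H''$ by $H'$, then $\mathcal L(H)$ is filtered by summands of $\mathcal L(H')\otimes\mathcal L(H'')$.

To kill $H^1$ we break the singularity into smaller ones. Choose a large $d$, and $c=f_0+t^aB_0\in X_d$ with $B_0$ squarefree and nonzero at $0$. Near $c$, Proposition \ref{product} gives a surjection $V\to\Phi$ with constant kernel. The composite $\Phi^\vee\to V^\vee\cong V\to\Phi$ is injective, because its kernel is constant and $\Phi^\vee$ has no sections. So $V^\vee$ is the direct sum of $\Phi^\vee$ and a constant sheaf. Put $P=Rj_*\mathcal L(V^\vee)$, where $j\colon U\to X$. Then $R\Gamma(S_a^\circ,\mathcal L(\Phi^\vee))$ is a direct summand of the stalk $P_c$.

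Map the space of monic quartics $B_1$ to $X$ by
\[ B_1\mapsto f_0+t^{a-4a_1}B_1^{a_1}B_0, \]
so that $t^4$ maps to $c$. Outside codimension two, $B_1$ has at least two simple roots at which $tB_0$ does not vanish. At the image of such a $B_1$, apply Proposition \ref{product} with $Z$ consisting of $0$ and the roots of $B_1$. It filters $\mathcal L(V^\vee)$ by external products whose factors are summands of the sheaves $\mathcal L(\Phi_{a_z}^\vee)$. At least two of the $a_z$ equal $a_1$, and these factors have no sections by Proposition \ref{monodromy}(a). By the K\"unneth formula, the stalk of $P$ at this point lies in degrees $\geq2$. By Lemma \ref{lefschetz}, applied to each graded part of $P$, so does $P_c$.
\end{proof}

\subsection{Proof of the vanishing theorem}

\begin{para}\label{test}
Let $T\subset\PP^1$ be finite, and let $Z_0\subset T$ have $e\leq R$ elements. Choose linear forms $\ell_z$ vanishing at the points $z\in Z_0$. Choose a squarefree form $B_0$ of degree $wd-(a_0+2w)e$ with no zeros in $T$. Our \emph{test family} is the map
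\[ \mu\colon H^0(\PP^1,\OO(2e))\to X,\qquad B_1\mapsto f_0+B_0B_1^w\prod_{z\in Z_0}\ell_z^{a_0}. \]
It sends the origin to the origin.

Suppose $B_1\neq0$, and let $Z$ be the union of $Z_0$ and the zeros of $B_1$. Then $\sum_{z\in Z}a_z\leq(a_0+2w+2)e\leq67wR$, so $6g\sum a_z\leq d$. Also $\deg B_0>2e$, so there is a simple zero. Thus Proposition \ref{product} applies at $\mu(B_1)$. For $z\in Z_0$ we have $a_z\geq a_0$ and $a_z\equiv-1\pmod w$, whatever $B_1$ may be. This is the reason for the exponent $w$.

Now let $P\in\pD^{\geq N}$ be a $\Gm$-equivariant complex on an invariant open subset $j\colon U'\to X$, and let $r\leq2e$. Suppose that the stalks of $Rj_*P$ at $\mu(B_1)$ lie in degrees $\geq r$ for every $B_1\neq0$. By Lemma \ref{lefschetz}, so does the stalk at the origin. By contraction, \emph{the cohomology of $P$ on $U'$ vanishes in degrees less than $r$}.
\end{para}

\begin{proof}[Proof of Theorem \ref{vanishing}(i) and (iii)]
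For (i), choose $Z_0\subset T$ with $e=\min(m,R)$ elements. Near $\mu(B_1)$, Proposition \ref{product} shows that $V_T^\vee$ is an extension of a constant sheaf by a direct sum of pullbacks from the local models. The sheaves $\F_\tau$ with $\tau\notin Z$ are constant there. Since $\Omega$ takes direct sums to tensor products, $\M_T$ is filtered by external products of sheaves on the local models. The factor at $z\in Z_0$ is $\F_0\otimes\Omega((\Phi_{a_z}^+)^\vee)$ on $S_{a_z}^{\circ\circ}$. It has no sections, by Proposition \ref{monodromy}(c). By the K\"unneth formula the stalk lies in degrees $\geq e$, and \S\ref{test} applies.

For (iii), take any set $T=Z_0$ of $R$ points. Near $\mu(B_1)$, the sheaf $\det V$ is the external product of the $\det\Phi_{a_z}$. Conclude in the same way by Proposition \ref{monodromy}(a).
\end{proof}

\begin{para}\label{pieces}
For (ii) we cut $\M_T$ into pieces, each of which gains two units per marked point, in degree or in weight. Let $m\leq R$. Evaluation $(\mathrm{ev}_\tau)\colon U\to\Pol^m$ at the points of $T$ is smooth, by interpolation.

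Let $j_0$ and $i_0$ be the inclusions of $\{\Delta\neq0\}$ and $\{\Delta=0\}$ in $\Pol$. Consider the following complexes on $\Pol$, each placed in the indicated degree of the grading on $\Omega$. The \emph{excess} is that degree plus the lower bound for the weights.
\[
\begin{array}{llccc}
&\text{complex}&\text{degree}&\text{weights}&\text{excess}\\[2pt]
(1)&Rj_{0*}(\F\otimes\Omega^b(\F^\vee))&b\geq2&\geq0&\geq2\\
(2)&E\otimes i_{0*}i_0^!\one[1]&1&\geq1&2\\
(3)&E\otimes Rj_{0*}\End^0(\F)&1&\geq0&1\\
(4)&i_{0*}i_0^!\F[1]&0&\geq1&1
\end{array}
\]
The weight bounds hold because $Rj_{0*}$ and $i_0^!$ do not lower weights. All four complexes are equivariant and have stalks in degrees $\geq0$. They lie in $\pD^{\geq\dim\Pol}$, since $\one$ and $\F$ are intermediate extensions. The complex (4) is the cone of $\F\to Rj_{0*}j_0^*\F$, so its stalks lie in degrees $\geq1$.

Put $A=\Omega(V^\vee)$. For $I\subset T$, let $\C_I$ be the tensor product over $A$ of the modules $\C(V_{\{\tau\}})$, $\tau\in I$. A \emph{piece} is a complex on $U$ of the form
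\[ P=\C_I\otimes\bigotimes_{\tau\in T\setminus I}\mathrm{ev}_\tau^*\G_\tau, \]
where each $\G_\tau$ is one of the complexes (1)--(4).
\end{para}

\begin{lem}\label{devissage}
In each degree, the derived pushforward of $\M_T$ from $U_T$ to $U$ is a finite successive extension of pieces.
\end{lem}

\begin{proof}
On $U_T$, the module $\M_T$ is the tensor product over $A$ of the modules $\F_\tau\otimes\Omega(V_{\{\tau\}}^\vee)$. By \S\ref{defC}, each of these contains $\C(V_{\{\tau\}})$, with quotient filtered by $E\otimes\End^0(\F_\tau)\otimes A$ and the $\F_\tau\otimes\Omega^b(\F_\tau^\vee)\otimes A$ for $b\geq2$. All these modules have free stalks. So $\M_T$ is filtered by the restrictions to $U_T$ of pieces involving only (1) and (3).

Any piece is a successive extension of complexes of the form $A\otimes\bigotimes_{\tau\in T}\mathrm{ev}_\tau^*(\cdot)$, where $A$ is lisse. By smooth base change and the K\"unneth formula, removing the divisor $\Delta(\tau)=0$ and pushing forward acts only on the factor at $\tau$. If that factor has type (1) or (3), nothing changes. If $\tau\in I$, use the exact sequence
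\[ 0\to\F_\tau\otimes\C_{I\setminus\tau}\to\C_I\to E\otimes\C_{I\setminus\tau}\to0. \]
It shows that the cone of the map from the piece to its pushforward is an extension of two pieces, with factors of types (4) and (2) at $\tau$. Treat the points of $T$ one after another.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}(ii)]
Let $P$ be the part of degree $k$ of a piece. Let $m_1$ be the number of its factors of type (1) or (2), and $m_2$ the number of type (3) or (4). Thus $m=|I|+m_1+m_2$. The proof of Lemma \ref{devissage} shows that $P\in\pD^{\geq N}(U)$. It also shows that $P$ has weights at least $-k+2m_1+m_2$, since the part of $A$ of degree $b$ is pure of weight $-b$. So $H^j(U,P)$ has weights at least $j-k+2m_1+m_2$. It remains to show that
\[ H^j(U,P)=0\qquad\text{for }j<2|I|+m_2. \]

Use the test family with $Z_0=T$, and work near $\mu(B_1)$ for $B_1\neq0$. Let $A'=\bigotimes_{z\in Z}\rho_z^*\Omega(\Phi_{a_z}^\vee)$. By Proposition \ref{product}(c), $A'$ is a subalgebra of $A$, and $A$ is filtered by sums of copies of $A'$. Moreover, $\C(V_{\{\tau\}})$ is obtained from $\rho_\tau^*\C(\Phi_{a_\tau}^+)$ by extension of scalars. By Proposition \ref{product}(b) and smooth base change, $\mathrm{ev}_\tau^*\G_\tau=\rho_\tau^*\mathrm{ev}_0^*\G_\tau$.

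Hence $P$ is a successive extension of external products of complexes on the $S_{a_z}^\circ$, all with stalks in degrees $\geq0$. The factor at $\tau\in I$ is a graded part of $\C(\Phi_{a_\tau}^+)$. Its cohomology lies in degrees $\geq2$, by Proposition \ref{second}. The factor at $\tau\in T\setminus I$ is a graded part of $\mathrm{ev}_0^*\G_\tau\otimes\Omega(\Phi_{a_\tau}^\vee)$. Its cohomology lies in degrees $\geq1$ in type (3), by Proposition \ref{monodromy}(b), and in type (4), by \S\ref{pieces}.

By the K\"unneth formula, the stalk at $\mu(B_1)$ of the pushforward of $P$ to $X$ lies in degrees at least $2|I|+m_2$. This number is at most $2m$, so \S\ref{test} gives the required vanishing. Thus $H^*(U,P)$ has weights at least $2m-k$, and Lemma \ref{devissage} finishes the proof.
\end{proof}

\begin{rem}
The nontriviality of $\det\Phi_a$ was used in Propositions \ref{monodromy}(c) and \ref{second}, and it cannot be dispensed with. In a family with symplectic symmetry, or with constant root number, the predicted average of $\tr\Theta^k$ changes when $k$ passes $n$. The analogue of Theorem \ref{primes} should then be false.
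\end{rem}

\end{document}
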